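\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
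\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fr}{Fr}
\numberwithin{equation}{section}

\title[Lifting mod $2$ Galois representations to the Witt vectors]
{Lifting mod $2$ Galois representations of global fields to the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global function field or a number field containing $\sqrt{-1}$, and let $k$ be a finite field of characteristic $2$. We show that, for odd $n$, each continuous representation $G_F\to\GL_n(k)$ is the reduction of a continuous representation $G_F\to\GL_n(W(k))$. Over an arbitrary number field the same holds for representations that are at most tamely ramified above $2$. Nothing is assumed about the image.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

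Let $F$ be a global field with absolute Galois group $G_F$, and let $W(k)$ be the Witt ring of a finite field $k$ of characteristic $p$. For odd $p$, a continuous representation $G_F\to\GL_n(k)$ may fail to lift even to $W(k)/p^2$. For $p=2$ it always lifts to $W(k)/4$. Both facts are due to Scavia \cite{Sca}, and they leave the following question.

\begin{question}
Suppose that $k$ has characteristic $2$. Is every continuous representation $G_F\to\GL_n(k)$ the reduction of a continuous representation $G_F\to\GL_n(W(k))$?
\end{question}

We prove that the answer is yes in every odd dimension, for all function fields, and for number fields under a condition at the places above $2$.

\begin{theorem}\label{thm:main}
Let $F$ be a global field, $k$ a finite field of characteristic $2$, and $\rhobar:G_F\to\GL_n(k)$ a continuous representation with $n$ odd. If $F$ is a number field, assume for each place $v\mid2$ that $\sqrt{-1}\in F_v$ or that $\rhobar$ is at most tamely ramified at $v$. Then $\rhobar$ lifts to a continuous representation $G_F\to\GL_n(W(k))$.
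\end{theorem}

Thus, over a function field or a number field containing $\sqrt{-1}$, every mod $2$ representation lifts to $W(k)$ after adding at most one trivial summand. Our second theorem has no condition on $F_v$ and prescribes the lift at finitely many places.

\begin{theorem}\label{thm:prescribed}
Let $F$ be a global field of characteristic different from $2$, let $k$ be a finite field of characteristic $2$, and let $\rhobar:G_F\to\GL_n(k)$ be continuous with $n$ odd. Let $T$ be a finite nonempty set of places containing those above $2$ and $\infty$ and those where $\rhobar$ ramifies. For $v\in T$, let $\rho_v$ be a lift of $\rhobar|_{G_{F_v}}$ to $W(k)$ whose determinant is the Teichm\"uller lift of $\det\rhobar$. Assume one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some lift of $\rhobar$ to $W(k)/4$ is unramified outside $T$ and is isomorphic to $\rho_v\bmod4$ at every $v\in T$.
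\item $H^1(\rhobar(G_F),\mathfrak{sl}_n(k))=0$.
\end{enumerate}
Then $\rhobar$ has a continuous lift to $W(k)$ that is isomorphic to $\rho_v$ at every $v\in T$.
\end{theorem}

Local lifts $\rho_v$ always exist, by \cite[Theorem~1.1]{LuoL} and a twist. So (b) alone implies that $\rhobar$ lifts to $W(k)$.

We do not settle the Question for even $n$, or in the dyadic cases that these theorems exclude. Our lifts may ramify at infinitely many primes.

\subsection{Relation to previous work}

Lifts modulo $p^2$ over global fields were constructed by Khare \cite{Kha} in dimension two, by B\"ockle \cite{Boc} under conditions on the image, and by Khare and Larsen \cite{KL} in dimension three over number fields containing $\mu_{p^2}$. Scavia proved that they always exist for $p=2$, and gave counterexamples for every odd $p$ \cite[Theorems~1.2 and~1.3]{Sca}. The obstruction modulo $p^2$ is additive in direct sums, so his counterexamples persist in odd dimension. Hence Theorem~\ref{thm:main} has no analogue for odd $p$. For $p=2$ and odd $n$, under its hypothesis above $2$, it replaces $W(k)/4$ by $W(k)$ in Scavia's theorem.

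Luo proved that every mod $p$ representation of a local Galois group lifts to $W(k)$ \cite{LuoL}. Over a global field he proved that a finitely ramified lift to characteristic zero always exists \cite[Theorem~1.1]{LuoG}, but his construction uses ramified extensions of $W(k)$. He conjectures that $W(k)$ suffices for semisimple $\rhobar$, and announces a forthcoming proof \cite[Remark~1.2(3)]{LuoG}. Theorem~\ref{thm:main} gives this conclusion in its range, and does not need semisimplicity.

Lifts to $W(k)$ itself are known when $F$ has characteristic $p$ \cite[Theorem~1.7]{Boc}, and for reducible two-dimensional representations \cite[Proposition~3.7]{KL}. Ramakrishna's method of auxiliary primes and its developments \cite{Ram,KLR,HR,FKP} give lifts for odd $p$ under hypotheses on the residual representation.

\subsection{Sketch of the proof}

Choose lifts $\rho_v$ to $W(k)$ at the bad places. The first task is to make their reductions modulo $4$ globally compatible. Each $\rho_v$ defines a quadratic form $q_v$ on the local $H^1$ of the adjoint representation, and the obstruction to compatibility is $\sum_vq_v$ (Sections~\ref{sec:quadratic} and~\ref{sec:proof}). In Section~\ref{sec:local} we lift $\rhobar|_{G_{F_v}}$ together with its socle filtration for a suitable normal subgroup. These lifts are unobstructed, and $q_v$ vanishes on the annihilator of their tangent space. So the obstruction can be removed by varying the $\rho_v$.

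The second task is to pass from $4$ to all powers of $2$ (Sections~\ref{sec:aux} and~\ref{sec:induction}). Auxiliary primes that split in a field $L$ containing the splitting field of $\rhobar$ remove the obstruction at each level, except on classes inflated from $\Gal(L/F)$. We remove this remainder by changing the previous digit of the lift. To do so we introduce primes at which inertia acts by $1-2x$, where $x$ is an idempotent or a nilpotent matrix of rank one. Idempotents are allowed because $-1\equiv1\pmod2$.

\subsection{Notation and conventions}

From now on $k$ has characteristic $2$, and all representations and cochains are continuous. We put $\cO=W(k)$, $\cO_m=\cO/2^m$, $M=M_n(k)$ and $\fs=\mathfrak{sl}_n(k)$, and we write $g\cdot x=gxg^{-1}$. The pairing
\[
\langle x,y\rangle=\Tr(\tr(xy)),\qquad \Tr=\Tr_{k/\F_2},
\]
identifies $M$ with its Cartier dual, and we use it to form cup products. If $n$ is odd, then $M=\fs\oplus k$ is an orthogonal decomposition and $[\fs,\fs]=\fs$. A \emph{root matrix} is a nilpotent matrix of rank one. The root matrices span $\fs$ over $\F_2$.

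For a place $v$ we fix a decomposition group $G_v$ and write $\inv_v:H^2(G_v,\F_2)\to\F_2$ for the invariant. If $v$ is finite and odd, then $Nv$ is the order of the residue field, $\sigma_v$ is a Frobenius lift, and $\tau_v$ generates tame inertia. If moreover $M$ and the cocycle $c$ are unramified at $v$, then
\begin{equation}\label{eq:tame}
\inv_v(z\cup c)=\langle z(\tau_v),c(\sigma_v)\rangle .
\end{equation}
For local and global duality we refer to \cite{Mil}.

\section{Quadratic forms attached to lifts modulo $4$}\label{sec:quadratic}

For $x,y\in M$ put
\[
\beta(x,y)=\sum_{i<j}(x_{ii}y_{jj}+x_{ij}y_{ji}).
\]
Then $\beta(x,x)$ is the second coefficient of the characteristic polynomial of $x$. Scavia discovered that this coefficient governs lifting modulo $4$ \cite[Section~3]{Sca}. We need the following explicit form of that relation.

\begin{lemma}\label{lem:phi}
There are quadratic forms $\varphi_g:M\to k$, for $g\in\GL_n(\cO_2)$, which are compatible with extension of $k$ and satisfy the following.
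\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi_{gh}(x)=\varphi_g(x)+\varphi_h(g^{-1}\cdot x)$.
\item $\varphi_g(x+y)+\varphi_g(x)+\varphi_g(y)=\beta(x,y)+\beta(g^{-1}\cdot x,g^{-1}\cdot y)$.
\item $\varphi_{1+2y}(x)=\tr(xy)^2$.
\item If $g$ and $x$ are block upper triangular of the same shape, with diagonal blocks $g_a$ and $x_a$, then $\varphi_g(x)=\sum_a\varphi_{g_a}(x_a)$.
\item $\varphi_g(1)=0$ if $\det g$ is a Teichm\"uller element.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=k^n$ with basis $e_1,\dots,e_n$. Let $V'\subset\Sym^2V$ be spanned by the squares, and put $\Lambda=\Sym^2V/V'$. The equivariant map $\iota:\Lambda\to V\otimes V$, $vw\mapsto v\otimes w+w\otimes v$, has cokernel $\Sym^2V$. It has the retraction $r$ that sends $e_i\otimes e_j$ to $e_ie_j$ if $i<j$ and to $0$ otherwise. We have $\beta(x,y)=\tr(r(x\otimes y)\iota)$, and $\delta_g=grg^{-1}-r$ is a map $\Sym^2V\to\Lambda$.

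Define a linear map $J:\cO_2^n\to\Sym^2(\cO_2^n)$ by $J(e_i)=e_i^2$, and let $\Fr$ be the Frobenius automorphism of $\cO_2$. Write $gJ\Fr(g)^{-1}-J=2a_g$. Using $J\bmod2$, we view $a_g$ as a map $V'\to\Sym^2V$. Both $\delta$ and $a$ are $1$-cocycles. Modulo $V'$, both $\delta_g$ and $a_g$ send $(ge_l)^2$ to $\sum_{i<j}g_{il}g_{jl}e_ie_j$. So there is a unique $\eta_g\in\End(\Sym^2V)$ that extends $a_g$, lifts $\delta_g$, and preserves the span of the $e_ie_j$ with $i<j$. Put
\[
\varphi_g(x)=\tr(\eta_g\circ\Sym^2x).
\]

The coboundary of $\eta$ kills $V'$ and has image in $V'$, so it contributes nothing to this trace. This gives (i). The polarization of $\varphi_g$ is $\tr((grg^{-1}-r)(x\otimes y)\iota)$, which gives (ii). For $g=1+2y$ we have $\delta_g=0$ and $a_g=\Fr(y)$, which gives (iii).

For (iv), grade $V$ by the blocks. The maps $r$ and $J$ preserve degrees, so we may pass to associated graded maps and assume that $g$ and $x$ are block diagonal. Then $\eta_g$ kills $e_ie_j$ whenever $i$ and $j$ lie in different blocks, and (iv) follows.

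By (i), $g\mapsto\varphi_g(1)$ is a homomorphism to the additive group of $k$. After enlarging $k$, the group $\SL_n(\cO_2)$ is perfect. Teichm\"uller diagonal matrices have odd order. This gives (v).
\end{proof}

Let $\mathcal H=M\times\F_2$, with product $(x,t)(y,u)=(x+y,t+u+\Tr\beta(x,y))$. By (i) and (ii), the rule
\[
g(x,t)=(g\cdot x,\ t+\Tr\varphi_g(g\cdot x))
\]
is an action of $\GL_n(\cO_2)$ on $\mathcal H$ by automorphisms. By (iii), $1+2y$ sends $(x,t)$ to $(x,t+\langle y,x\rangle)$.

Let $G$ be a profinite group and $\rhobar:G\to\GL_n(k)$ a representation. Let $s:G\to\GL_n(\cO_2)$ be a map of sets lifting $\rhobar$, and write $s(g)s(h)=(1+2o(g,h))s(gh)$. For $c\in Z^1(G,M)$ put
\begin{equation}\label{eq:theta}
\theta_s(c)(g,h)=\Tr\bigl(\beta(c(g),g\cdot c(h))+\varphi_{s(g)}(g\cdot c(h))\bigr).
\end{equation}
With $\dot c(g)=(c(g),0)\in\mathcal H$, this is the central element $\dot c(g)\,\bigl(s(g)\dot c(h)\bigr)\,\dot c(gh)^{-1}$. Bracketing the product of $\dot c(g)$, $s(g)\dot c(h)$ and $s(g)s(h)\dot c(l)$ in the two possible ways gives the first of the identities
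\begin{equation}\label{eq:dtheta}
d\theta_s(c)=o\cup c,\qquad \theta_{(1+2b)s}(c)=\theta_s(c)+b\cup c .
\end{equation}
The second holds for every $1$-cochain $b$, by the action of $1+2b(g)$ on $\mathcal H$.

If $s$ is a homomorphism, the class of $\theta_s(c)$ is the image of $c$ under the connecting map of the central extension $0\to\F_2\to\mathcal H\to M\to0$. So it depends only on the class of $c$. We denote it by $q_s(c)\in H^2(G,\F_2)$. Heisenberg groups give quadratic forms in the same way in \cite{PR}.

\section{Local lifts along a socle filtration}\label{sec:local}

In this section $n$ is arbitrary and $K$ is a nonarchimedean local field. We assume that $K$ has odd residue characteristic or is a finite extension of $\Q_2(\sqrt{-1})$. Put $G=G_K$. For a closed normal subgroup $R$ and a $G$-module $N$, let $H^1_R(N)$ be the kernel of $H^1(G,N)\to H^1(R,N)$.

\begin{lemma}\label{lem:standard}
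There is a closed normal subgroup $R\subset G$ with $H^2(G/R,\F_2)=0$ and the following property. For each finite $k[G]$-module $A$ that is semisimple over $R$, there is a class of lifts of $A$ to the rings $\cO_m$, called \emph{standard} and containing $A$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H^1_R(\End A)$ is its own annihilator under local duality.
\item A standard lift to $\cO_m$ has a standard lift $\alpha$ to $\cO_{m+1}$. For such an $\alpha$, the lift $(1+2^mz)\alpha$ is standard if the cocycle $z$ has class in $H^1_R(\End A)$.
\item If $\alpha$ is a standard lift to $\cO_2$, then $\varphi_{\alpha(r)}(x)=0$ for $r\in R$ and $x\in\End_R(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Odd residue characteristic.} Let $R$ be the inertia group. Then $G=R\rtimes\widehat\Z$, and (a) is the duality of unramified classes. For a finite $\F_2[R]$-module $N$ we have $H^2(R,N)=0$, and $H^1(R,N)$ is naturally isomorphic to the coinvariants $N_R$.

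Let $U$ be an absolutely simple $R$-module over a finite extension $E$ of $k$. The space $(\End U)_R$ is dual to $\End_R(U)=E$, so the trace $H^1(R,\End U)\to H^1(R,E)$ is bijective. By successive approximation, $U$ has exactly one lift to $W(E)$ with Teichm\"uller determinant, up to isomorphism.

Call an $\cO[R]$-lattice standard if it becomes a direct sum of such lifts after a finite extension of $k$. Every simple $k[R]$-module has a standard lift, since it is absolutely simple over its endomorphism field. By uniqueness and flat base change, every $R$-map between the reductions modulo $2$ of two standard lattices lifts. By induction the same holds for the reductions modulo $2^m$.

Call a lift of $A$ standard if its restriction to $R$ is the reduction of a standard lattice. The Frobenius conjugate of that lattice is again standard, so the intertwining operator given by Frobenius lifts. This proves the first part of (b), and the second part is immediate.

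By Lemma~\ref{lem:phi}(i) and (ii), on matrices $x$ fixed by $g$ the value $\varphi_g(x)$ is additive in $x$ and invariant under simultaneous conjugation. To prove (c), we may therefore enlarge $k$ and take $\alpha|_R$ block diagonal, with absolutely simple residual blocks and Teichm\"uller block determinants. We may also take $x$ supported on a single block. If this block is off the diagonal, we reorder the blocks and apply Lemma~\ref{lem:phi}(iv). Otherwise $x$ is a scalar on that block, and we apply (iv) and (v).

\emph{Dyadic fields.} The degree $d=[K:\Q_2]$ is even. By Diekert's theorem \cite{Die}, $G$ is the profinite group with generators $\sigma,\tau,x_0,\dots,x_d$, subject to three conditions. The normal closure of the $x_i$ is pro-$2$. We have $\sigma\tau\sigma^{-1}=\tau^{2^f}$, where $2^f$ is the order of the residue field. Finally there is one relation
\[
w(\sigma,\tau,x_0)=x_1^{2^e}[x_1,x_2]\cdots[x_{d-1},x_d],
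\]
for a certain integer $e$ and a profinite word $w$ that becomes trivial when $x_0=1$.

Let $R$ be the normal closure of $x_0,x_1,x_3,\dots,x_{d-1}$. It is pro-$2$, so it acts trivially on $A$. The group $\Phi=G/R$ is generated by the tame group $\Phi_0=\langle\sigma,\tau\rangle$ and $d/2$ further elements, subject only to the pro-$2$ condition. The group $\Phi_0$ is an extension of $\widehat\Z$ by a group of odd order. Hence, for every finite $\F_2[\Phi]$-module $N$,
\[
H^2(\Phi,N)=0,\qquad \dim H^1(\Phi,N)=\dim N^\Phi+\tfrac d2\dim N .
\]
So $H^1_R(\End A)=H^1(\Phi,\End A)$ is isotropic. It has half the dimension of $H^1(G,\End A)$ by the local Euler characteristic formula, which proves (a). Call a lift standard if it is trivial on $R$. Then (b) follows from $H^2(\Phi,\End A)=0$, and (c) from $\varphi_1=0$.
\end{proof}

The proof of the next proposition uses the socle argument of \cite[Section~4]{LuoL}, applied to $R$ in place of $G$. For odd residue characteristic, compare the minimally ramified lifts of \cite{CHT}. Similar Lagrangians occur for quivers in \cite{Boz}.

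\begin{proposition}\label{prop:local}
For every $\rhobar:G\to\GL_n(k)$ there are a lift $\rho_2$ to $\cO_2$ and a subgroup $\cL\subset H^1(G,M)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(1+2z)\rho_2$ lifts to $\cO$ for every cocycle $z$ with class in $\cL$;
\item $q_{\rho_2}$ vanishes on $\cL^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V=k^n$. Define $G$-submodules $V_i$ by letting $V_0=0$ and letting $V_i/V_{i-1}$ be the socle of the $R$-module $V/V_{i-1}$. Choose an adapted basis. Let $\fp\subset M$ be the stabilizer of the filtration, let $\fn\subset\fp$ be the ideal acting trivially on the graded pieces, and put $\fl=\fp/\fn$. The sequences
\[
0\to\fn\to\fp\to\fl\to0,\qquad 0\to\fl\to M/\fn\to M/\fp\to0
\]
are dual. Let $\delta:H^1(G,\fl)\to H^2(G,\fn)$ and $\delta':(M/\fp)^G\to H^1(G,\fl)$ be their connecting maps, which are adjoint.

We claim that $\delta$ maps $H^1_R(\fl)$ onto $H^2(G,\fn)$. By Lemma~\ref{lem:standard}(a), an element of $(M/\fp)^G$ that annihilates $\delta H^1_R(\fl)$ is sent by $\delta'$ into $H^1_R(\fl)$. It is therefore represented by some $f\in M$ that is $R$-invariant modulo $\fn$. Suppose that $f$ preserves $V_{i-1}$. It then induces an $R$-equivariant map $V_i/V_{i-1}\to V/V_{i-1}$. The source is semisimple, so the image lies in the socle, and $f$ preserves $V_i$. By induction $f\in\fp$, which proves the claim.

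Consider a block upper triangular lift to $\cO_m$ with standard diagonal blocks. Lift these blocks to standard blocks over $\cO_{m+1}$. The obstruction to completing them to a triangular lift lies in $H^2(G,\fn)$, and twisting the blocks by $z\in H^1_R(\fl)$ changes it by $\delta z$. By the claim we can make it vanish. So every lift of this kind extends to $\cO$. Let $\rho_2$ be one of them over $\cO_2$. Let $\cL$ be the image in $H^1(G,M)$ of the classes in $H^1(G,\fp)$ that map into $H^1_R(\fl)$. Then (i) holds.

Next we show that $\cL^\perp\subset\cL$. A class in $\cL^\perp$ annihilates $H^1(G,\fn)$, so it comes from some $c\in H^1(G,\fp)$. The image of $c$ in $H^1(G,\fl)$ annihilates $H^1_R(\fl)\cap\ker\delta$, and hence lies in $H^1_R(\fl)+\operatorname{im}\delta'$. We may change $c$ by the boundary of an element of $(M/\fp)^G$. So we may assume that this image lies in $H^1_R(\fl)$, as required.

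Finally, represent a class in $\cL$ by a cocycle $c$ with values in $\fp$ whose diagonal part is inflated from $G/R$ and has values in $\fl^R$. By Lemma~\ref{lem:phi}(iv) and the formula for $\beta$, the cocycle $\theta_{\rho_2}(c)$ depends only on the diagonal blocks of $\rho_2$ and $c$. By Lemmas~\ref{lem:phi}(i) and~\ref{lem:standard}(c), it is inflated from $G/R$. Since $H^2(G/R,\F_2)=0$, this proves (ii).
\end{proof}

\section{Obstructions and auxiliary primes}\label{sec:aux}

In this section and the next, $F$ is a global field of characteristic different from $2$, the integer $n\geq3$ is odd, and $\rhobar:G_F\to\GL_n(k)$ is fixed. All lifts are required to have Teichm\"uller determinant. Since $n$ is odd, any lift can be normalized in this way by a unique twist with values in $1+2\cO$. Put $\Gamma_m=\ker(\SL_n(\cO)\to\SL_n(\cO_m))$.

Let $L_0$ be the field cut out by $\rhobar$. Let $L$ be the largest subextension of $L_0(\mu_{2^\infty})/L_0$ of exponent $2$, and put $H=\Gal(L/F)$. Let $T$ be a set of places as in Theorem~\ref{thm:prescribed}. A \emph{split prime} is a prime outside $T$ that splits completely in $L$. It satisfies $Nv\equiv1\pmod4$.

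\subsection{The obstruction pairing}

Let $T\subset P\subset S$ be finite sets of places, and let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Let $N$ be a finite $\F_2[G_S]$-module. Consider pairs $\omega=(o,(b_v)_{v\in P})$, where $o\in Z^2(G_S,N)$ and $db_v=o|_{G_v}$.

Let $c\in Z^1(G_S,N^\vee)$ vanish on $G_v$ for all $v\in S\setminus P$. The group $H^3(G_S,\F_2)$ is detected at the real places, so $o\cup c=de$ for some cochain $e$. Put
\begin{equation}\label{eq:pairing}
\{\omega,c\}=\sum_{v\in P}\inv_v(e+b_v\cup c)+\sum_{v\in S\setminus P}\inv_v(e).
\end{equation}
By reciprocity this is independent of $e$. It is unchanged if a pair $(df,(f|_{G_v}))$ is added to $\omega$, or if $S$ is enlarged with unramified data at the new places. If $c=da$, we can take $e=o\cup a$, and we obtain
\begin{equation}\label{eq:coboundary}
\{\omega,da\}=\sum_{v\in S\setminus P}\inv_v(o\cup a).
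\end{equation}
For $P=S$, formula \eqref{eq:pairing} is the perfect Poitou--Tate pairing between $H^2_c(G_S,N)$ and $H^1(G_S,N^\vee)$; see \cite[I, Section~4 and II, Section~3]{Mil} and \cite[Section~2.3]{LuoG}.

Now let $\rho_m:G_S\to\GL_n(\cO_m)$ lift $\rhobar$. For $v\in P$, let $\rho_v$ be a lift of $\rho_m|_{G_v}$ to $\cO_{m+1}$ or to $\cO$. Choose a map of sets $s:G_S\to\GL_n(\cO_{m+1})$ lifting $\rho_m$, with Teichm\"uller determinant, and write
\[
s(g)s(h)=(1+2^mo(g,h))s(gh),\qquad \rho_v\equiv(1+2^mb_v)s .
\]
This gives a pair $\omega$ with $N=\fs$, and we put $\ob(c)=\{\omega,c\}$. Replacing $\rho_v$ by $(1+2^mz)\rho_v$ adds $\inv_v(z\cup c)$ to $\ob(c)$. If $P=S$, then $\ob=0$ exactly when $\rho_m$ has a lift $G_S\to\GL_n(\cO_{m+1})$ that is $\Gamma_m$-conjugate to $\rho_v$ at every $v\in S$.

Suppose that $S\setminus T$ consists of split primes. Then $\ob$ is already defined on $Z^1(H,\fs)$ for $P=T$. Choosing local lifts at the split primes does not change it there.

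\subsection{Auxiliary primes}

The first lemma is a standard use of duality; compare \cite[Lemma~5.1]{LuoG}.

\begin{lemma}\label{lem:inertia}
Take $P=S$. Let $\Omega/F$ be a finite Galois extension, unramified outside $S$, that contains $L$ and the field cut out by $\rho_m$. Suppose that $\ob$ vanishes on $H^1(\Gal(\Omega/F),\fs)$. Then $\rho_m$ has a lift $\rho_{m+1}$ to $\cO_{m+1}$ that is $\Gamma_m$-conjugate to $\rho_v$ at every $v\in S$. Moreover, each prime $v\notin S$ where $\rho_{m+1}$ ramifies splits completely in $\Omega$, and $\rho_{m+1}(\tau_v)=1+2^mx$ for a root matrix $x$.
\end{lemma}

\begin{proof}
The functional $\ob$ factors through the restriction $H^1(G_S,\fs)\to\Hom(G_\Omega,\fs)$. Root matrices span $\fs$, so by Chebotarev's theorem
\[
\ob(c)=\sum_i\langle x_i,c(\sigma_{v_i})\rangle
\]
for some root matrices $x_i$ and distinct primes $v_i\notin S$ split in $\Omega$. Add the $v_i$ to $S$, with the local lifts $\sigma_{v_i}\mapsto1$, $\tau_{v_i}\mapsto1+2^mx_i$ over $\cO_{m+1}$. By \eqref{eq:tame}, the new obstruction vanishes on the classes unramified at all $v_i$. It can therefore be made zero by changing these local lifts by unramified cocycles.
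\end{proof}

For $g\in H$ and $\chi\in H^1(L,\F_2)$, put ${}^g\chi(\gamma)=\chi(g^{-1}\gamma g)$. The next proof combines the density argument of \cite{KLR} with the use of three primes, as in the case $p=2$ of Shafarevich's theorem \cite[Chapter~IX]{NSW}. The symbols $\ell(\fq,\fq)$ below are spins in the sense of \cite{FIMR}.

\begin{lemma}\label{lem:three}
Let $\Omega/F$ be a finite Galois extension containing $L$ and unramified outside $S\supset T$. Let $a_w\in H^1(L_w,\F_2)$ be given for the places $w$ of $L$ above $S$. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $a_w\neq0$ for some $w\mid v$, then $v$ is a split prime, and either all the $a_{w'}$ with $w'\mid v$ are unramified or only one of them is nonzero.
\item $\sum_w\inv_w(a_w\cup\psi)=0$ for every $\psi\in\Hom(\Gal(\Omega/L),\F_2)$.
\end{enumerate}
Then there is $\chi\in H^1(L,\F_2)$ with local components $a_w$ that ramifies outside $S$ at exactly three primes $\fq_1,\fq_2,\fq_3$. These lie over distinct primes of $F$ that split completely in $\Omega$, and ${}^g\chi$ is locally trivial at each $\fq_i$ for all $g\neq1$.
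\end{lemma}

\begin{proof}
Let $L'$ be the maximal extension of $L$ of exponent $2$ unramified outside $S$. The functional $\psi\mapsto\sum_w\inv_w(a_w\cup\psi)$ defines an element $\gamma\in\Gal(L'/L)$, which is trivial on $L'\cap\Omega$ by (ii). Let $\mathcal P$ be the set of primes of $L$ outside $S$ that have degree one over $F$, split in $\Omega$, and have Frobenius $\gamma$ in $L'$. It has positive Dirichlet density. For each $\fq\in\mathcal P$, duality gives a character $\chi_\fq$ with components $a_w$ that ramifies outside $S$ exactly at $\fq$.

For $\fq,\fr\in\mathcal P$ that are equal or not $H$-conjugate, define
\[
\ell(\fq,\fr):H\setminus\{1\}\to\F_2,\qquad g\mapsto{}^g\chi_\fr(\sigma_\fq).
\]
For such a function $u$ put $u^*(g)=u(g^{-1})$. By (i), the class $\chi_\fq\cup{}^g\chi_\fr$ vanishes above $S$ for $g\neq1$. So reciprocity gives $\ell(\fr,\fq)=\ell(\fq,\fr)^*$.

Suppose that $g$ has order $2$, and consider the Evens norm \cite{Eve} of $\chi_\fq$ in $H^2(L^g,\F_2)$. By the double coset formula, its localization is $\chi_\fq\cup{}^g\chi_\fq$ at a place that splits in $L$. At any other place it is the norm of the local component. Hence it vanishes above $S$, and it is unramified at the remaining places except the one below $\fq$. Reciprocity gives $\ell(\fq,\fq)(g)=0$.

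Thus $\ell(\fq,\fq)$ is symmetric and vanishes on involutions, so it has the form $u+u^*$. There are a function $u$ and a set $\mathcal P'\subset\mathcal P$ of positive upper density such that $\ell(\fq,\fq)=u+u^*$ on $\mathcal P'$.

Let $\mathcal A\subset\mathcal P$ have positive upper density. We claim that, for all but finitely many $\fr\in\mathcal P$, each function $t$ equals $\ell(\fq,\fr)$ on a subset of $\mathcal A$ of positive upper density. Otherwise, for any $j$, choose pairwise nonconjugate primes $\fr_1,\dots,\fr_j$ and functions $t_1,\dots,t_j$ for which this fails. The characters ${}^g\chi_{\fr_i}$ ramify at distinct primes, so they are independent. By Chebotarev's theorem, $\mathcal A$ then has upper density at most $(1-2^{1-|H|})^j$. This is impossible for large $j$.

By the claim, choose $\fq_1\in\mathcal P'$ so that both of the sets
\[
\mathcal A_2=\{\fq\in\mathcal P':\ell(\fq,\fq_1)=u^*\},\qquad
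\mathcal A_3=\{\fq\in\mathcal P':\ell(\fq,\fq_1)=u\}
\]
have positive upper density. Applying the claim to $\mathcal A_3$, choose $\fq_2\in\mathcal A_2$ and $\fq_3\in\mathcal A_3$ with $\ell(\fq_3,\fq_2)=u^*$. The character $\chi=\chi_{\fq_1}+\chi_{\fq_2}+\chi_{\fq_3}$ has components $3a_w=a_w$. For each $i$ we have $\sum_j\ell(\fq_i,\fq_j)=(u+u^*)+u+u^*=0$.
\end{proof}

\subsection{A lemma on matrices}

Let $\cX\subset\fs$ consist of the root matrices and the nonzero idempotents of even rank. Let $C(x)$ be the centralizer of $x$ in $\fs$. Its annihilator in $\fs$ is $[x,\fs]=[x,M]$. The following is a version in characteristic $2$ of the principle that local derivations are derivations \cite{Kad}.

\begin{lemma}\label{lem:derivation}
Let $\phi:\fs\to\fs$ be additive, with $\phi(x)\in[x,\fs]$ for all $x\in\cX$. Then $\phi=[b,\,\cdot\,]$ for some $b\in\fs$. Equivalently, the kernel of the bracket $\fs\otimes_{\F_2}\fs\to\fs$ is $\sum_{x\in\cX}x\otimes C(x)$.
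\end{lemma}

\begin{proof}
The two statements are dual under $(\phi,x\otimes y)\mapsto\langle\phi(x),y\rangle$, so we prove the first. Extend $\phi$ to $M$ by zero on scalars. Then $[e,\phi(e)]=\phi(e)$ for every idempotent $e$, since $e$ or $1+e$ has even rank. Also $[x,\phi(x)]=0$ for every root matrix $x$. These identities persist when an inner derivation is subtracted.

The matrix $\phi(E_{ii})$ is supported off the diagonal in row and column $i$. The identity for $E_{ii}+E_{jj}$ shows that $\phi(E_{ii})$ and $\phi(E_{jj})$ have the same $(i,j)$ entry. After subtracting an inner derivation, we may therefore assume that all $\phi(E_{ii})$ vanish.

Let $y=\phi(tE_{ij})$ with $i\neq j$. For a diagonal idempotent $D$ with $D_{ii}\neq D_{jj}$, the matrix $D+tE_{ij}$ is idempotent. Since $[E_{ij},y]=0$, we get $[D,y]=y$ for all such $D$. These equations force $y=f_{ij}(t)E_{ij}$ for some $f_{ij}(t)\in k$. For distinct $i,j,l$, the $(i,l)$ entry of the identity for the idempotent $E_{jj}+sE_{ij}+tE_{jl}+stE_{il}$ reads
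\[
f_{il}(st)=sf_{jl}(t)+f_{ij}(s)t .
\]
Taking $s=t=1$ shows that $f_{ij}(1)=b_i+b_j$ for some $b_i\in k$. Subtracting a diagonal inner derivation, we may assume that all $f_{ij}(1)$ vanish. Taking $s=1$ and then $t=1$ gives $f_{il}=f_{jl}=f_{ij}$. Taking $s=t$ gives $f_{il}(s^2)=0$. So $\phi$ vanishes on the space $U$ of matrices with zero diagonal.

Let $g=1+E_{ji}$ and $l\neq i,j$. By the same argument in another basis, $\phi=[b',\,\cdot\,]$ on $g\cdot U$ for some $b'$. The matrices $E_{la}$ and $E_{al}$ with $a\neq l$ lie in $U\cap g\cdot U$ and generate the algebra $M$. So $b'$ is a scalar. Hence $\phi$ vanishes on $g\cdot tE_{ij}$, which lies in $t(E_{ii}+E_{jj})+U$. Thus $\phi$ vanishes on $\fs$.
\end{proof}

\section{From $W(k)/4$ to $W(k)$}\label{sec:induction}

\begin{theorem}\label{thm:criterion}
For $v\in T$, let $\rho_v$ be a lift of $\rhobar|_{G_v}$ to $\cO$. Suppose that the obstruction $\ob$ attached to $\rhobar$ and the $\rho_v$ vanishes on $H^1(H,\fs)$. Then $\rhobar$ has a lift to $\cO$ that is $\Gamma_1$-conjugate to $\rho_v$ at every $v\in T$.
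\end{theorem}

We keep these hypotheses throughout the section.

\subsection{Local lifts at split primes}

For a finite odd prime $v$ and $t\in2\cO$, there is a tame representation of $G_v$ given by
\begin{equation}\label{eq:steinberg}
\tau_v\mapsto1+tE_{12},\qquad \sigma_v\mapsto(Nv)^{-1/n}\diag(Nv,1,\dots,1).
\end{equation}
Let $v$ be split and $x\in\cX$. A tame lift to $\cO$ has \emph{type $x$} if it sends $\tau_v$ to $1-2\tilde x$, where $\tilde x$ lifts $x$ and is either idempotent or $\GL_n(\cO)$-conjugate to $E_{12}$. There is such a lift with $\sigma_v\mapsto1$ modulo $4$. For an idempotent we take $\sigma_v\mapsto1$, and for a root matrix we conjugate \eqref{eq:steinberg}.

Every $y\in C(x)$ lifts to a matrix commuting with $\tilde x$. This gives the following freedom.
\begin{enumerate}[label=\textup{(F)}]
\item For $m\geq1$ and $y\in C(x)$, a lift of type $x$ can be replaced by another one, with the same image of $\tau_v$, in which the image of $\sigma_v$ is multiplied by $1+2^my$ modulo $2^{m+1}$.
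\end{enumerate}

\subsection{The first lift}

For each $x\in\cX$ choose a different split prime $v$, and prescribe there the lift $\sigma_v\mapsto1$, $\tau_v\mapsto1+2x$ to $\cO_2$. This does not change $\ob$ on $H^1(H,\fs)$. Lemma~\ref{lem:inertia} with $\Omega=L$ gives a lift $\rho_2^0$ of $\rhobar$ to $\cO_2$. After conjugating the $\rho_v$ by elements of $\Gamma_1$, it agrees with them on $T$. Outside $T$ it ramifies at a finite set $Q$ of split primes. For $v\in Q$ we have $\rho_2^0(\tau_v)=1+2x_v$ with $x_v\in\cX$, and every element of $\cX$ occurs. We fix $Q$ and the $x_v$.

All global lifts $\rho_j$ to $\cO_j$ with $j\geq2$ considered below satisfy $\rho_j(\tau_v)\equiv1+2x_v\pmod4$ for $v\in Q$. Each is unramified outside a finite set $S\supset T\cup Q$, where $S\setminus T$ consists of split primes. We call $\rho_j$ \emph{good} if it comes with lifts to $\cO$ of its restrictions at all $v\in S$, such that these are $\Gamma_1$-conjugate to the given $\rho_v$ on $T$ and have type $x_v$ on $Q$.

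Write $\rho_j\equiv1+2X\pmod4$ on $G_{L_0}$. Then $X:G_{L_0}\to\fs$ is an equivariant homomorphism. Let $\Omega(\rho_j,r)$ be the compositum of $L(\mu_{2^r})$ and the field cut out by $\rho_j$. Since $[\fs,\fs]=\fs$, the commutator subgroup of $\Gamma_1/\Gamma_j$ is $\Gamma_2/\Gamma_j$. So the $\rho_j(\tau_v)$ with $v\in Q$ generate $\Gamma_1/\Gamma_j$. These $\tau_v$ fix $L(\mu_{2^r})$. Hence, for $E=L_0$ and for $E=L$,
\[
\Gal(\Omega(\rho_j,r)/E)=\Gamma_1/\Gamma_j\times\Gal(L(\mu_{2^r})/E).
\]
Every homomorphism from this group to an $\F_2$-vector space therefore has the form
\begin{equation}\label{eq:characters}
\phi\circ X+\psi,
\end{equation}
where $\phi$ is additive on $\fs$ and $\psi$ factors through $\Gal(L(\mu_{2^r})/E)$.

\subsection{Twisting the last digit}\label{ss:twist}

Let $m\geq1$, let $\rho_{m+1}$ be a lift as above, and let $x$ be a root matrix. Let $\chi$ be given by Lemma~\ref{lem:three} for $\Omega=\Omega(\rho_{m+1},m+1)$ and some local components $a_w$.

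Let $G_F$ act on $\Map(H,\fs)$ by $(\gamma f)(g)=\gamma\cdot f(\gamma^{-1}g)$. By Shapiro's lemma, $\chi x$ corresponds to a cocycle $\hat h$ with values in this module. The restriction of $\hat h$ to $G_L$ has components ${}^g\chi\,(g\cdot x)$. Let $h$ be the sum of the components of $\hat h$. We call $(1+2^mh)\rho_{m+1}$ the \emph{twist by $(\chi,x)$}.

At $v\in T$ the twist is $\Gamma_m$-conjugate to $\rho_{m+1}$. At a prime of $S\setminus T$ above which all $a_w$ vanish, it equals $\rho_{m+1}$. At each of the three new primes it is given by $\sigma_v\mapsto1$ and $\tau_v\mapsto1+2^mx$, for suitable choices of $G_v$ and $\sigma_v$. Since $Nv\equiv1\pmod{2^{m+1}}$ there, this local representation lifts to $\cO$ by \eqref{eq:steinberg}.

\begin{proposition}\label{prop:correct}
Let $\rho_{m+1}$ be $\rho_2^0$ if $m=1$, and a good lift if $m\geq2$. Then there is a good lift $\rho'_{m+1}\equiv\rho_{m+1}\pmod{2^m}$ whose obstruction vanishes on $Z^1(H,\fs)$.
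\end{proposition}

\begin{proof}
In this proof we form obstructions with $P=T$.

\emph{Step 1: the effect of one twist.} Let $a_{v,g}\in\F_2$, for $v\in Q$ and $g\in H$, satisfy
\begin{equation}\label{eq:condition}
\sum_{v,g}a_{v,g}\,g^{-1}\cdot x_v=0 .
\end{equation}
Prescribe that ${}^g\chi$ be unramified at $v\in Q$ with ${}^g\chi(\sigma_v)=a_{v,g}$, and that $\chi$ be trivial above $S\setminus Q$. Condition (i) of Lemma~\ref{lem:three} is clear. Condition (ii) follows from \eqref{eq:tame}, \eqref{eq:characters} and \eqref{eq:condition}. We claim that twisting by $(\chi,x)$, and suitably conjugating the local lifts on $T$, adds
\begin{equation}\label{eq:change}
\sum_{v,g}a_{v,g}\,\langle[x_v,g\cdot x],c(g)\rangle
\end{equation}
to $\ob(c)$ for every $c\in Z^1(H,\fs)$.

Add the three new primes to $S$. For $v\in T$ write $\hat h|_{G_v}=d\hat t_v$, and let $t_v$ be the sum of the components of $\hat t_v$. Lift $\hat h$ and $\hat t_v$ to cochains with values in $\Map(H,\mathfrak{sl}_n(\cO_2))$, where $G_F$ acts on $\mathfrak{sl}_n(\cO_2)$ through $\rho_{m+1}\bmod4$. Let $\tilde h$ and $\tilde t_v$ be the sums of their components. For the twist we use the section $(1+2^m\tilde h)s$ and the local lifts $\gamma_v^{-1}\rho_v\gamma_v$, where $\gamma_v$ lifts $1+2^m\tilde t_v$. We correct determinants by scalars. Multiplying out shows that the pair $(o,(b_v))$ changes by
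\begin{equation}\label{eq:difference}
\Bigl(\tfrac12d\tilde h+2^{m-1}h\star h,\ \bigl(\tfrac12(d\tilde t_v-\tilde h)+2^{m-1}t_v\star h\bigr)_{v\in T}\Bigr).
\end{equation}
Here $\star$ is the cup product for matrix multiplication followed by projection to $\fs$.

In \eqref{eq:difference}, replace $\tilde h$, $\tilde t_v$ and the left factor of each product by the cochains of which they are the sums. This gives a pair $\hat\omega=(\hat o,(\hat b_v))$ with values in $\Map(H,\fs)$, whose components sum to \eqref{eq:difference}. The transpose of summation is the diagonal map $\fs\to\Map(H,\fs)$. It sends $c$ to the coboundary of the element $(c(g))_{g\in H}$. By \eqref{eq:coboundary}, the change in $\ob(c)$ is therefore
\[
\sum_{v\in S\setminus T}\ \sum_{g\in H}\langle\inv_v(\hat o_g),c(g)\rangle,
\]
where $\inv_v$ also denotes the isomorphism $H^2(G_v,\fs)\to\fs$.

Let $v\in S\setminus T$. Since $Nv\equiv1\pmod4$, quadratic characters of $G_v$ lift to $\Z/4$ and have square zero. By the local properties of $\chi$, all the products ${}^g\chi\cup{}^{g'}\chi$ then vanish at $v$. So $\hat h\star h$ contributes nothing. Computing the other term with a lift of ${}^g\chi$ to $\Z/4$ gives
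\[
\inv_v(\hat o_g)=[\inv_v(X\cup{}^g\chi),\,g\cdot x].
\]
For $v\in Q$ this is $a_{v,g}[x_v,g\cdot x]$. At the three new primes $X$ vanishes, and at the remaining primes ${}^g\chi$ vanishes. This proves the claim.

\emph{Step 2: several twists.} Let $u_{v,g}\in\fs$, for $v\in Q$ and $g\in H$, satisfy
\begin{equation}\label{eq:tensor}
\sum_{v,g}(g^{-1}\cdot x_v)\otimes(g^{-1}\cdot u_{v,g})=0\quad\text{in }\fs\otimes_{\F_2}\fs .
\end{equation}
Expand the $g^{-1}\cdot u_{v,g}$ in an $\F_2$-basis of root matrices. The coefficients of each basis element satisfy \eqref{eq:condition}. Apply Step~1 to the basis elements in turn, enlarging $S$ each time. In total this adds $\sum_{v,g}\langle[x_v,u_{v,g}],c(g)\rangle$ to $\ob(c)$. For $v\in Q$ it leaves the image of $\tau_v$ unchanged and multiplies the image of $\sigma_v$ by $1+2^m\sum_gu_{v,g}$.

\emph{Step 3: the choice of the $u_{v,g}$.} For $v\in Q$ put $y_v=X(\sigma_v)$ if $m=1$, and $y_v=0$ if $m\geq2$. The obstruction cocycle $o$ of $\rho_{m+1}$ satisfies $\inv_v(o)=[x_v,y_v]$ on $Q$, and has invariant zero at the other primes of $S\setminus T$. For $m\geq2$ this holds because local lifts exist. For $m=1$ we take $S=T\cup Q$ and evaluate the relator $\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-Nv}$ modulo $8$. So \eqref{eq:coboundary} gives
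\begin{equation}\label{eq:obda}
\ob(da)=\sum_{v\in Q}\langle[x_v,y_v],a\rangle\qquad(a\in\fs).
\end{equation}

Since $\sum_v[x_v,\fs]=\fs$, we can choose the $u_{v,g}$ with $g\neq1$ so that
\begin{equation}\label{eq:choice}
\sum_{v,g}\langle[x_v,u_{v,g}],c(g)\rangle=\ob(c)\qquad\text{for all }c\in Z^1(H,\fs).
\end{equation}
The $u_{v,1}$ do not affect this, since $c(1)=0$. Choose them so that $\sum_gu_{v,g}=y_v$. Comparing \eqref{eq:choice} for $c=da$ with \eqref{eq:obda}, we find that $\sum_{v,g}g^{-1}\cdot[x_v,u_{v,g}]=0$. So the tensor in \eqref{eq:tensor} lies in the kernel of the bracket. By Lemma~\ref{lem:derivation}, we can make it vanish by adding elements of $C(x_v)$ to the $u_{v,1}$.

Now apply Step~2. By \eqref{eq:choice}, the new obstruction vanishes on $Z^1(H,\fs)$. We have $y_v+\sum_gu_{v,g}\in C(x_v)$, so by (F) the new representation has a lift of type $x_v$ at every $v\in Q$. By Section~\ref{ss:twist}, it has the required local lifts at the other places. So it is good.
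\end{proof}

\subsection{The next digit}

The next proof varies Frobenius at fixed auxiliary primes and moves ramification from one prime to others. Both devices appear, over ramified coefficient rings, in \cite[Sections~5 and~7]{LuoG}.

\begin{proposition}\label{prop:next}
Let $m\geq2$, and let $\rho_m$ be a good lift whose obstruction vanishes on $Z^1(H,\fs)$. Then $\rho_m$ is the reduction of a good lift $\rho_{m+1}$.
\end{proposition}

\begin{proof}
Take $P=S$ and $\Omega=\Omega(\rho_m,m+1)$. Let $c\in H^1(\Gal(\Omega/F),\fs)$ satisfy $c(\tau_v)\in[x_v,\fs]$ for all $v\in Q$. We claim that $\ob(c)=0$.

Apply \eqref{eq:characters} with $E=L_0$. By the definition of $L$, it gives $c|_{G_L}=\phi\circ X$. By Lemma~\ref{lem:derivation}, $\phi=[b,\,\cdot\,]$ with $b\in\fs$. The map $\phi$ is equivariant and $\fs$ has trivial centre, so $b$ is fixed by $G_F$. Put $A=\mathfrak{sl}_n(\cO_2)$, and let $\partial$ be the connecting map of
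\[
0\to\fs\to A(1)\to\fs\to0 .
\]
The class $\partial b$ restricts to $[b,X]$ on $G_L$. Hence $c+\partial b$ is inflated from $H$, and $\ob(c)=\ob(\partial b)$.

Since $m\geq2$, the group $\Gamma_m/\Gamma_{m+2}$ is isomorphic to $A$. The local lifts are defined over $\cO$, so there is an obstruction class in $H^2_c(G_S,A)$ to lifting $\rho_m$ to $\cO_{m+2}$. It maps to our class in $H^2_c(G_S,\fs)$. The transpose of this map is $H^1(G_S,\fs)\to H^1(G_S,A(1))$, which kills $\partial b$. So $\ob(\partial b)=0$, and the claim follows.

By the claim, the restriction of $\ob$ to $H^1(\Gal(\Omega/F),\fs)$ has the form $c\mapsto\sum_{v\in Q}\langle y_v,c(\tau_v)\rangle$ with $y_v\in C(x_v)$. Using (F), we change the local lifts on $Q$ so that it vanishes. Lemma~\ref{lem:inertia} now gives a lift $\rho_{m+1}$ with the required behaviour on $S$. It may ramify at finitely many further primes, which split in $\Omega$. We add these to $S$ and treat them one at a time.

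Let $v$ be such a prime, with $\rho_{m+1}(\tau_v)=1+2^mx$. Let $w\mid v$ be the place of $L$ with decomposition group $G_v$. Take $a_w$ ramified and all other local components zero. By \eqref{eq:characters}, every quadratic character of $\Gal(\Omega(\rho_{m+1},m+1)/L)$ factors through $\Gal(\Omega/L)$, and so is trivial at $w$. Hence Lemma~\ref{lem:three} applies. The twist by $(\chi,x)$ is unramified at $v$, so it lifts to $\cO$ there. It also lifts at the three new primes, and it is unchanged up to $\Gamma_m$-conjugacy at the other places of $S$. After all the further primes have been treated, the lift is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Apply Proposition~\ref{prop:correct} to $\rho_2^0$. Then apply Propositions~\ref{prop:next} and~\ref{prop:correct} alternately. This gives good lifts $\rho_m$ for all $m\geq2$, with $\rho_{m+1}\equiv\rho_m\pmod{2^m}$. Their limit is a continuous lift to $\cO$. At $v\in T$ it is $\Gamma_1$-conjugate to $\rho_v$ modulo every power of $2$, and hence over $\cO$ by compactness.
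\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:prescribed}}\label{sec:proof}

For $n=1$ the Teichm\"uller lift proves both theorems. If $F$ has characteristic $2$, Theorem~\ref{thm:main} is a case of \cite[Theorem~1.7]{Boc}, which lifts mod $p$ representations to $W(k)$ over fields of characteristic $p$. So we may keep the setting of Section~\ref{sec:aux}.

We first describe how $\ob$ changes when $T$ is enlarged. Let $g\in H$. Suppose that $k^n=V_0\oplus V_1$ is a decomposition stable under $\rhobar(g)$, and that $\rhobar(g)$ is trivial on $V_0$. Let $x\in\End(V_0)$ be a root matrix. Choose a prime $v\notin T$ with Frobenius $g$. At $v$, lift $V_1$ to an unramified representation and $V_0$ to a representation of the form \eqref{eq:steinberg} with $\tau_v\mapsto1+2x$ modulo $4$. Normalize the determinant and add $v$ to $T$. By \eqref{eq:tame}, this adds to $\ob$ the functional
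\begin{equation}\label{eq:extra}
H^1(H,\fs)\to\F_2,\qquad c\mapsto\langle x,c(g)\rangle .
\end{equation}

\begin{lemma}\label{lem:survivors}
If $c\in H^1(H,\fs)$ is killed by all the functionals \eqref{eq:extra}, then $c$ is inflated from $\Gal(L_0/F)$ and is trivial at every real place.
\end{lemma}

\begin{proof}
For $g\in\Gal(L/L_0)$ take $V_0=k^n$. This gives $c(g)=0$, which is the first assertion.

For a complex conjugation $g$, take $V_0$ trivial and $V_1$ free over $k[G_v]$. Then $\dim V_0$ is odd and $H^1(G_v,M)=\End(V_0)$. The class of $c$ is orthogonal to all root matrices of $\End(V_0)$, so it is a scalar. It has trace zero, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prescribed}]
In case (a), normalize the determinant of the given lift modulo $4$, and conjugate the $\rho_v$ so that they lift its restrictions. Then $\ob=0$. In case (b), Lemma~\ref{lem:survivors} shows that the functionals \eqref{eq:extra} span the dual of $H^1(H,\fs)$. So $\ob$ can be made to vanish on $H^1(H,\fs)$ by enlarging $T$. In both cases Theorem~\ref{thm:criterion} applies.
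\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T_1$ be the set of finite places $v\in T$ that are odd or satisfy $\sqrt{-1}\in F_v$. For $v\in T_1$, Proposition~\ref{prop:local} gives a lift modulo $4$ and a subgroup $\cL_v$. Let $\rho_v$ extend this lift to $\cO$. At the other finite places of $T$ we have $v\mid2$, and $\rhobar$ factors through the tame quotient of $G_v$. This quotient has $2$-cohomological dimension one, so we can choose a lift $\rho_v$ that factors through it. At an archimedean place $\rhobar$ is a sum of trivial and regular representations, and we choose any lift.

Normalize the determinants, and put $q_v=\inv_v\circ\,q_{\rho_v\bmod4}$. By \eqref{eq:dtheta}, the normalization does not change $q_v$ on $H^1(G_v,\fs)$, since scalars are orthogonal to $\fs$. Also by \eqref{eq:dtheta}, we may take $e=\theta_s(c)$ in \eqref{eq:pairing}. This gives
\begin{equation}\label{eq:sum}
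\ob(c)=\sum_{v\in T}q_v(c)\qquad(c\in H^1(H,\fs)).
\end{equation}

Let $B$ be the group of functionals on $H^1(H,\fs)$ generated by those in \eqref{eq:extra} and by the maps $c\mapsto\inv_v(z\cup c)$ with $v\in T_1$ and $z\in\cL_v$. Let $c$ be killed by $B$. For $v\in T_1$ we have $q_v(c)=0$ by Proposition~\ref{prop:local}(ii). At the archimedean places $q_v(c)=0$ by Lemma~\ref{lem:survivors}. At the remaining places, the same lemma shows that $c$ is inflated from the tame quotient. Then so is the cocycle \eqref{eq:theta}, and again $q_v(c)=0$.

By \eqref{eq:sum}, $\ob$ vanishes on the annihilator of $B$, so $\ob\in B$. By Proposition~\ref{prop:local}(i), we can therefore cancel $\ob$ on $H^1(H,\fs)$ by changing the lifts on $T_1$ and adding primes to $T$. Theorem~\ref{thm:criterion} now gives a lift of $\rhobar$ to $W(k)$.
\end{proof}

\begin{thebibliography}{FIMR}

\bibitem[Boc]{Boc} G.~B\"ockle, \emph{Lifting mod $p$ representations to characteristics $p^2$}, J. Number Theory \textbf{101} (2003).

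\bibitem[Boz]{Boz} T.~Bozec, \emph{Quivers with loops and generalized crystals}, Compos. Math. \textbf{152} (2016).

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem[Die]{Die} V.~Diekert, \emph{\"Uber die absolute Galoisgruppe dyadischer Zahlk\"orper}, J. Reine Angew. Math. \textbf{350} (1984).

\bibitem[Eve]{Eve} L.~Evens, \emph{A generalization of the transfer map in the cohomology of groups}, Trans. Amer. Math. Soc. \textbf{108} (1963).

\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. \textbf{228} (2022).

\bibitem[FIMR]{FIMR} J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013).

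\bibitem[HR]{HR} S.~Hamblen and R.~Ramakrishna, \emph{Deformations of certain reducible Galois representations, II}, Amer. J. Math. \textbf{130} (2008).

\bibitem[Kad]{Kad} R.~Kadison, \emph{Local derivations}, J. Algebra \textbf{130} (1990).

\bibitem[Kha]{Kha} C.~Khare, \emph{Base change, lifting, and Serre's conjecture}, J. Number Theory \textbf{63} (1997).

\bibitem[KL]{KL} C.~Khare and M.~Larsen, \emph{Liftable groups, negligible cohomology and Heisenberg representations}, arXiv:2009.01301.

\bibitem[KLR]{KLR} C.~Khare, M.~Larsen and R.~Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. \textbf{127} (2005).

\bibitem[Luo1]{LuoL} Y.~Luo, \emph{Lifting mod $p$ Galois representations over local fields}, arXiv:2610.38581.

\bibitem[Luo2]{LuoG} Y.~Luo, \emph{Lifting mod $p$ Galois representations over global fields}, arXiv:2612.44356.

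\bibitem[Mil]{Mil} J.~S.~Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PR]{PR} B.~Poonen and E.~Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[Ram]{Ram} R.~Ramakrishna, \emph{Lifting Galois representations}, Invent. Math. \textbf{138} (1999).

\bibitem[Sca]{Sca} F.~Scavia, \emph{The lifting problem for Galois representations of global fields}, arXiv:2611.17255.

\end{thebibliography}

\end{document}
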